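# Bands of resonances for normally hyperbolic trapped sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the semiclassical resonances of smooth Schrödinger operators on $\mathbb R^n$ whose trapped set is a normally hyperbolic symplectic manifold of class $C^1$ and of any codimension. In every strip of depth $O(h)$, they lie in bands determined by the linearized flow. Each isolated band obeys a Weyl law, and its mean decay rate is given by the transverse Lyapunov exponents. Such a Weyl law was known for the first band, in codimension two and under $r$-normal hyperbolicity [Dy1]. The proof rests on propagation estimates for bounded times, which we derive from a symbolic calculus at distance $\sqrt h$ from the trapped set.

## 1. Introduction

This paper is about the resonances of
$$P=-h^2\Delta_g+V(x)\quad\text{on }\mathbb R^n,\tag{1.1}$$
where $g$ is a smooth metric, Euclidean outside a compact set, and $V$ is a smooth real potential which is analytic near infinity and decays there. We call $\gamma(z)=-\operatorname{Im}z/h$ the decay rate of a resonance $z$.

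When the trapped set at energy $E_0$ is the top of a non-degenerate barrier with exponents $\lambda_j$, the resonances within $O(h)$ of $E_0$ are
$$z=E_0-ih\sum_j\lambda_j\big(\alpha_j+\tfrac12\big)+o(h),\qquad\alpha_j\in\mathbb N.\tag{1.2}$$
This is due to Sjöstrand [Sj1] and Briet, Combes and Duclos [BCD] for analytic potentials, and to Bony, Fujiié, Ramond and Zerzeri [BFRZ] for smooth ones. Gérard and Sjöstrand [GS1] found a similar lattice for a hyperbolic closed orbit. In both cases the trapped set $K$ is a symplectic manifold, and the flow is hyperbolic in the normal directions. This structure also describes the transition states of chemical reactions [GSWW] and the photon regions of black holes [WZ]. We ask what remains of (1.2) when $K$ has any dimension $2d<2n$ and carries arbitrary dynamics.

A resonance-free strip next to the real axis was obtained by Gérard and Sjöstrand [GS2] for analytic operators, by Wunsch and Zworski [WZ] in codimension two, and by Nonnenmacher and Zworski [NZ] for all smooth $K$. Below that strip, Dyatlov [Dy1] isolated a first band and proved a Weyl law for it. He assumes that $K$ has codimension two, that the flow is $r$-normally hyperbolic for a large $r$, and that the normal expansion rates satisfy $\lambda_{\max}<2\lambda_{\min}$. Under $r$-normal hyperbolicity for every $r$, he found deeper gaps in [Dy2]. Section 2.2 of [Dy1] proposes the problems of a Weyl law in the further bands, of the weaker pinching $\lambda_{\max}<3\lambda_{\min}$, and of higher codimension. A complete band structure is known in the related setting of prequantum Anosov maps and contact Anosov flows, by the work of Faure and Tsujii [FT1, FT2].

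We solve these three problems for the operators (1.1). We assume only that $K$ is $C^1$ and that its stable and unstable bundles are continuous. Nothing is required of the flow inside $K$. We show that the decay rates lie near explicit intervals $B_0,B_1,\dots$. If $B_k$ is disjoint from the others, the corresponding band contains
$$\binom{k+n-d-1}{k}\frac{\operatorname{vol}(K\cap p^{-1}(J))}{(2\pi h)^d}+o(h^{-d})$$
resonances with real part in $J$, where $p$ is the symbol of $P$. Moreover, (1.2) remains true on average in this band, with the $\lambda_j$ replaced by Lyapunov exponents. Section 2.1 contains the statements.

The mechanism is visible on the model $P=P_K\otimes1+1\otimes\frac\lambda2(x\,hD_x+hD_x\,x)$, with $P_K$ self-adjoint. Its propagator is
$$e^{-itP_K/h}\otimes\mathcal L^t,\qquad\mathcal L^tu(x)=e^{-\lambda t/2}u(e^{-\lambda t}x).$$
The first factor is unitary. By Taylor's formula, the second splits into components $x^k$ which decay at the rates $\lambda(k+\frac12)$. In general there is no such product structure, but one appears in the limit when we magnify phase space by $h^{-1/2}$ around a point of $K$. This needs only one derivative of $K$. We show that norms and traces can be computed from these limits, which gives the propagation estimates of Section 2.2. From them we approximate certain exact functions of the distorted operator, up to errors that are small in norm. The Poisson–Jensen formula shows that this accuracy is enough to count eigenvalues.

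Several ingredients come from earlier work. Linearization at scale $\sqrt h$ is used in [NZ, FT1], and Taylor projectors on anisotropic spaces in [FT1, FT2]. Escape functions at that scale appear in [SZ]. Integration of the resolvent along two gaps is used in [Dy1]. Operator-valued symbols along a symplectic manifold are classical [BM], and Lemma A.2 is an instance of the method of limit operators [RRS]. Appendix A collects the notation and the general tools.

## 2. Setting and results

### 2.1. Asymptotics of resonances

We make the following assumption at infinity.

**(H1)** The metric $g$ is smooth and Euclidean outside a compact set. The potential $V\in C^\infty(\mathbb R^n;\mathbb R)$ has a holomorphic extension to a set $\{|\operatorname{Re}x|>C,\ |\operatorname{Im}x|<|x|/C\}$, which tends to $0$ at infinity.

After conjugation by $(\det g)^{1/4}$, the operator $P$ acts on $L^2(\mathbb R^n,dx)$. Its resonances are the eigenvalues of the distorted operator $P_\theta$ (see [Hu] and Section 2.2). We denote by $\operatorname{Res}_J(P)$ the resonances with real part in $J$, repeated according to their algebraic multiplicity.

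Let $p=|\xi|_g^2+V(x)$, and let $\Phi^t$ be its Hamiltonian flow. For $J\Subset(0,\infty)$, let $K_J$ be the set of points of $p^{-1}(J)$ whose trajectory is bounded. It is compact when $J$ is compact. We fix an open interval $I\Subset(0,\infty)$ and put $K=K_I$.

**(H2)** $K$ is a symplectic submanifold of $T^*\mathbb R^n$ of class $C^1$ and of dimension $2d<2n$.

**(H3)** The symplectic orthogonal $N$ of $TK$ has a continuous invariant splitting $N=E_+\oplus E_-$, with $|d\Phi^{\mp t}X|\le Ce^{-ct}|X|$ for $X\in E_\pm$ and $t\ge0$.

Invariance of the symplectic form implies that $E_\pm$ are Lagrangian in $N$, hence of rank $m=n-d$. We write $\operatorname{vol}$ or $d\kappa$ for the symplectic volume on $K$.

For $\kappa\in K$, let $D^t_\kappa=d\Phi^t(\kappa)|_{E_+}$. It transports functions on $E_+(\kappa)$ to functions on $E_+(\Phi^t\kappa)$ by
$$\mathcal L^t_\kappa u=|\det D^t_\kappa|^{-1/2}\,u\circ(D^t_\kappa)^{-1}.\tag{2.1}$$
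This preserves the bundle $\mathcal P^k$ of homogeneous polynomials of degree $k$ on $E_+$. We give $\mathcal P^k$ the norm for which the $x^\alpha/\sqrt{\alpha!}$ are orthonormal in orthonormal coordinates. If $\sigma_1,\dots,\sigma_m$ are the singular values of $D^t_\kappa$, those of $\mathcal L^t_\kappa$ on $\mathcal P^k$ are
$$\prod_j\sigma_j^{-\alpha_j-1/2},\qquad|\alpha|=k.\tag{2.2}$$

We call $\gamma\ge0$ a *gap value* if every $\mathcal P^k$ has a continuous invariant splitting $\mathcal P^k_{\rm slow}\oplus\mathcal P^k_{\rm fast}$ such that, for some $C,c>0$ and all $t\ge0$,
$$\|\mathcal L^t|_{\mathcal P^k_{\rm fast}}\|\le Ce^{-(\gamma+c)t},\qquad\|\mathcal L^{-t}|_{\mathcal P^k_{\rm slow}}\|\le Ce^{(\gamma-c)t}.\tag{2.3}$$
This is an exponential dichotomy in the sense of Sacker and Sell [SS]. The slow part vanishes for large $k$, and we set $r_\gamma(\kappa)=\sum_k\dim\mathcal P^k_{\rm slow}(\kappa)$. The number $0$ is always a gap value, with $r_0=0$.

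For an explicit criterion, define $B_k=[\beta_k^-,\beta_k^+]$ by
$$\beta_k^-=\lim_{t\to\infty}\frac1t\inf_K\log\big(|\det D^t|^{1/2}\|(D^t)^{-1}\|^{-k}\big),\qquad
\beta_k^+=\lim_{t\to\infty}\frac1t\sup_K\log\big(|\det D^t|^{1/2}\|D^t\|^k\big).$$
By (2.2), every $\gamma\geq 0$ outside $\bigcup_kB_k$ is a gap value. In that case $r_\gamma$ is the sum of $\binom{k+m-1}k$ over the $k$ with $\beta_k^+<\gamma$.

From now on, $J\subset I$ is a compact interval with $\operatorname{vol}(K_{\partial J})=0$. This is automatic when $d\ge1$. Indeed, $d(p|_K)=0$ at the density points of a level set of $p|_K$. Since $H_p$ is tangent to the symplectic manifold $K$, it vanishes at these points, and so does $\xi$. Then $d\xi=0$ on the tangent space at a density point, which contradicts (H2).

**Theorem 2.1 (Band structure).** *Assume (H1)–(H3), and let $G$ be a compact set of gap values. For small $h$, there is no resonance in $J-ihG$. For each $\chi\in C_0^\infty(\mathbb R^n)$, there is $N_0$ such that $\|\chi(P-z)^{-1}\chi\|\le h^{-N_0}$ on this set.*

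**Theorem 2.2 (Weyl law).** *Assume (H1)–(H3), and let $\gamma$ be a gap value. Then*
$$\#\{z\in\operatorname{Res}_J(P);\ \gamma(z)<\gamma\}=(2\pi h)^{-d}\Big(\int_{K_J}r_\gamma\,d\kappa+o(1)\Big).$$

When $m=1$, we have $B_k=(k+\frac12)[\lambda_{\min},\lambda_{\max}]$, where $\lambda_{\min}$ and $\lambda_{\max}$ are the extreme expansion rates on $E_+$. If
$$(2k+1)\lambda_{\max}<(2k+3)\lambda_{\min},$$
then each of the bands $0,\dots,k$ contains $(2\pi h)^{1-n}(\operatorname{vol}K_J+o(1))$ resonances. This is the statement predicted in [Dy1, Section 2.2]. Note that $C^1$ is the regularity which ordinary normal hyperbolicity preserves under perturbations [HPS].

We next locate the resonances inside the bands. By the multiplicative ergodic theorem, the exponents $\lambda_j(\kappa)=\lim t^{-1}\log\sigma_j(D^t_\kappa)$ exist for almost every $\kappa$. By analogy with (1.2), put
$$\gamma_\alpha(\kappa)=\sum_{j=1}^m\lambda_j(\kappa)\big(\alpha_j+\tfrac12\big),\qquad\alpha\in\mathbb N^m.$$
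For a gap value $\gamma$, (2.2) and (2.3) show that the decay exponents of $\mathcal L^t$ on the slow bundle are exactly the $\gamma_\alpha<\gamma$. In particular, their number is $r_\gamma$.

**Theorem 2.3 (Decay rates).** *Assume (H1)–(H3). For every $\gamma>0$,*
$$\limsup_{h\to0}\,(2\pi h)^d\sum_{z\in\operatorname{Res}_J(P)}(\gamma-\gamma(z))_+\le\sum_{\alpha\in\mathbb N^m}\int_{K_J}(\gamma-\gamma_\alpha)_+\,d\kappa.\tag{2.4}$$
*If $\gamma$ is a gap value, the limit exists and equality holds.*

**Corollary 2.4.** *Let $\gamma'<\gamma''$ be gap values, and let $\phi$ be continuous and convex on $[\gamma',\gamma'']$ and zero elsewhere. Then*
$$\limsup_{h\to0}\,(2\pi h)^d\sum_{z\in\operatorname{Res}_J(P)}\phi(\gamma(z))\le\sum_\alpha\int_{K_J}\phi(\gamma_\alpha)\,d\kappa,$$
*with convergence and equality when $\phi$ is affine on $[\gamma',\gamma'']$.*

*Suppose also that, almost everywhere, all the $\gamma_\alpha(\kappa)$ in $(\gamma',\gamma'')$ equal $\bar\gamma(p(\kappa))$ for a continuous function $\bar\gamma$. Then, for every $\epsilon>0$, all but $o(h^{-d})$ resonances of this band satisfy $|\gamma(z)-\bar\gamma(\operatorname{Re}z)|<\epsilon$.*

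The last hypothesis holds for an isolated $B_k$ when $m=1$ or $k=0$, provided the energy levels of $K$ are regular and ergodic. Related concentration results are due to Sjöstrand [Sj2] and Klein [Kl] for damped waves, and to Faure and Tsujii [FT1] for prequantum maps.

Near a saddle point, any prescribed number of bands is isolated.

**Proposition 2.5 (Saddle points).** *Assume (H1), with $g$ Euclidean. Let $E_0>0$ and $1\le m<n$, and suppose that $K_{\{E_0\}}=\{(0,0)\}$ and*
$$V(x)=E_0-\sum_{j\le m}\frac{\lambda_j^2}4x_j^2+\sum_{j>m}\frac{\omega_j^2}4x_j^2+O(x^3),\qquad\lambda_j,\omega_j>0.$$
*Let $\gamma>0$ differ from all the numbers $\sum_j\lambda_j(\alpha_j+\frac12)$. If $I$ is a small enough neighborhood of $E_0$, then (H2) and (H3) hold with $d=n-m$, and $\gamma$ is a gap value with $r_\gamma=\#\{\alpha\in\mathbb N^m;\ \sum_j\lambda_j(\alpha_j+\frac12)<\gamma\}$.*

In general, the bands may overlap from some depth on. Beyond the last gap, we have the inequality (2.4) but no asymptotic formula. We also leave open the size of the remainder in Theorem 2.2, and we do not treat other geometries at infinity.

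### 2.2. Propagation near the trapped set

Choose $R_0$ so large that, for $|x|\ge R_0$, the metric is Euclidean, $V$ is analytic, and
$$2\xi^2-x\cdot\nabla V\ge c>0\quad\text{on }p^{-1}(I).\tag{2.5}$$
Then $|x|^2$ is uniformly convex along trajectories in that region, and $K\subset\{|x|\le R_0\}$.

Let $F(x)=\chi_0(|x|)x$, where $\chi_0$ is smooth, nondecreasing, equal to $0$ below $R_0+1$ and to $1$ above $R_1=R_0+2$. We distort by $x\mapsto x+i\theta F(x)$ with $\theta=Mh$. This gives
$$P_\theta=\operatorname{Op}(p-ihMq+h^2p_2),\qquad q=H_p(F\cdot\xi),\quad p_2\in S(\langle\xi\rangle^2).$$
On $p^{-1}(I)$ we have $q\ge\chi_0\,(2\xi^2-x\cdot\nabla V)\ge c\chi_0$.

Given $\Gamma>0$, we require $M\inf I>\Gamma+1$. Then $P_\theta-z:H^2\to L^2$ is Fredholm of index $0$ for $\operatorname{Re}z\in I$ and $|\operatorname{Im}z|\le(\Gamma+1)h$. The eigenvalues of $P_\theta$ in that region are the resonances. The cut-off resolvents of $P$ and $P_\theta$ agree for cut-offs supported in $\{|x|<R_0\}$.

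Let $p_0=f(p)\in S(1)$, where $0\le f'\in C_0^\infty(\mathbb R)$ and $f(E)=E$ near $\bar I$. Put $P_0=\operatorname{Op}(p_0)$. From now on $\Phi^t$ denotes the flow of $p_0$, which changes nothing on $p^{-1}(I)$. For $\psi\in C_0^\infty(I;[0,1])$, define
$$U(t)=\operatorname{Op}(\psi(p)e_t)\,e^{-itP_0/h},\qquad e_t=\exp\Big(-M\int_0^tq\circ\Phi^{-\tau}d\tau\Big).$$
Since $(\partial_t+H_{p_0}+Mq)e_t=0$, this is an approximate propagator:
$$(hD_t+P_\theta)U(t)=h^2\operatorname{Op}(r_t)\,e^{-itP_0/h},\tag{2.6}$$
with $r_t\in S(1)$ locally uniformly in $t$. The next result transfers the dichotomy (2.3) to $U(t)$.

**Theorem 2.6 (Propagation estimates).** *Assume (H1)–(H3), and fix $\psi$ and $\Gamma$. There exist $M$ and an invertible operator $W$, with $\|W^{\pm1}\|$ polynomially bounded in $h^{-1}$, which have the following property. For each gap value $\gamma\le\Gamma$ there are $C,c>0$ such that, for every $T>0$, some symbol $a$ satisfies*
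$$\|WU(t)\operatorname{Op}(1-a)W^{-1}\|\le Ce^{-(\gamma+c)t},\qquad\|WU(-t)\operatorname{Op}(a)W^{-1}\|\le Ce^{(\gamma-c)t}$$
*for $0\le t\le T$ and $h\le h(T)$.*

The symbol $a$ is concentrated within $\sqrt h$ of $K$, and $\operatorname{Op}(a)$ plays the role of a projector onto the slow bundle.

## 3. Proof of the propagation estimates

Fix compact intervals $J_1,J_2\subset I$ with $\operatorname{supp}\psi\subset\mathring J_1$ and $J_1\subset\mathring J_2$. Let $\delta$ and $\delta_1$ be the distances to $K$ and to $K_{J_1}$. At $\kappa\in K$ we write $X=X_0+X_++X_-\in T_\kappa K\oplus E_+\oplus E_-$. The blow-up of a symbol $a$ at $\rho$ is
$$a^\rho(X)=a(\rho+\sqrt hX).$$

Let $\mathcal A$ be the set of $a\in\bigcup_jS_{1/2}(\langle\delta/\sqrt h\rangle^j)$ with the following property. For each $\kappa\in K$ there is a function $a_\kappa$, independent of $X_0$, such that $a^{\kappa_h}\to a_\kappa$ locally uniformly whenever $h\to0$ and $K\ni\kappa_h\to\kappa$. We also set
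$$\mathcal J=\mathcal A\cap\bigcap_jS_{1/2}(\langle\delta_1/\sqrt h\rangle^{-j}).$$

We call $a_\kappa$ the normal symbol of $a$. It is a function on $N_\kappa$, which the symplectic form identifies with $T^*E_+(\kappa)$. Its Weyl quantization with $h=1$ is an operator $\hat a_\kappa$ acting on functions on $E_+(\kappa)$.

**Lemma 3.1.** *(i) The set $\mathcal A$ is an algebra for $\#$, stable under complex conjugation and composition with $\Phi^t$, and $\mathcal J$ is an ideal. The map $a\mapsto\hat a_\kappa$ respects products and adjoints, and*
$$\widehat{(a\circ\Phi^t)}_\kappa=(\mathcal L^t_\kappa)^{-1}\,\hat a_{\Phi^t\kappa}\,\mathcal L^t_\kappa.$$

*(ii) Every continuous family of Schwartz functions on the $N_\kappa$, vanishing for $\kappa\notin K_{J_1}$, is the normal symbol of an element of $\mathcal J$.*

*(iii) Let $a\in\mathcal J$, and let $\phi(s)/s^2$ be continuous on $[0,\infty)$. With $s_j$ denoting singular values,*
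$$(2\pi h)^d\operatorname{tr}\operatorname{Op}(a)\to\int_K\operatorname{tr}\hat a_\kappa\,d\kappa,\qquad(2\pi h)^d\sum_j\phi(s_j(\operatorname{Op}(a)))\to\int_K\sum_j\phi(s_j(\hat a_\kappa))\,d\kappa.$$

*Proof.* (i) Products are handled by property (b) of Appendix A. For the flow, use
$$\Phi^t(\kappa_h+\sqrt hX)=\Phi^t\kappa_h+\sqrt h\,d\Phi^tX+O(h|X|^2).$$
On $N_\kappa$, the map $d\Phi^t$ is the cotangent lift of $D^t_\kappa$, and (2.1) quantizes it exactly.

(ii) Let $f_\kappa(X)$ be the product of $a_\kappa(X_++X_-)$ and of a Gaussian in $X_0$ with integral $1$ for the symplectic volume. Put
$$a(\rho)=h^{-d}\int_Kf_\kappa\big((\rho-\kappa)/\sqrt h\big)\,d\kappa.$$
A ball of radius $r$ meets $K_{J_1}$ in a set of volume $O(r^{2d})$, which gives the symbol estimates. In a $C^1$ chart of $K$, dominated convergence gives $a^{\kappa_h}(X)\to\int_{T_\kappa K}f_\kappa(X-Y)\,dY=a_\kappa(X)$.

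(iii) We have $\operatorname{tr}\operatorname{Op}(a)=(2\pi h)^{-n}\int a\,d\rho$. The complement of a neighborhood of $K_{J_1}$ contributes $O(h^\infty)$. Near a point of $K_{J_1}$, use the $C^1$ coordinates $\rho=\kappa+\sqrt hX$, with $X$ in a fixed subspace transverse to $K$. Lebesgue measure is the product of the symplectic volumes of $T_\kappa K$ and $N_\kappa$. So dominated convergence gives the limit $\int_K(2\pi)^{-m}\int_{N_\kappa}a_\kappa\,d\kappa$, which is the first formula. Applied to the powers of $\bar a\#a$, it gives the second formula for $\phi(s)=s^{2j}$, $j\geq1$. The general case follows by approximating $\phi(s)/s^2$ uniformly by polynomials in $s^2$. ∎

The operator $W$ will be built from an escape function which is only Lipschitz.

**Lemma 3.2.** *There is a bounded Lipschitz function $s$ on $T^*\mathbb R^n$, vanishing on $K$ and $C^1$ along the flow, such that*
$$H_{p_0}s\ge c\,\delta\,\mathbf 1_{\{|x|\le R_1,\ p\in J_1\}}-C|s|\,\mathbf 1_{\{|x|>R_1\}}.\tag{3.1}$$
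*If $K\ni\kappa_h\to\kappa\in K$, then $h^{-1/2}s^{\kappa_h}$ converges locally uniformly to a function $s_\kappa$ independent of $X_0$. For $\kappa\in K_{J_1}$,*
$$c|X_+|-C|X_-|\le s_\kappa(X)\le C|X_+|-c|X_-|.\tag{3.2}$$

*Proof.* Let $\varpi$ be a $C^1$ retraction of a neighborhood of $K$ onto $K$, and put $y(\rho)=\rho-\varpi(\rho)$. At $\kappa\in K$, the differential $dy$ vanishes on $T_\kappa K$, and $dy(X)-X\in T_\kappa K$. Fix $T_0$ such that
$$|d\Phi^{\pm T_0}X|-|d\Phi^{\mp T_0}X|\ge2|X|\qquad\text{on }E_\pm.$$
Let $Q_\pm(\rho)$ be smooth matrices which are $\epsilon_0$-close to the projections $X\mapsto X_\pm$ on a neighborhood of $K_{J_2}$ in $K$. Near $K$, define the locally Lipschitz functions
$$s_0=|Q_+y|-|Q_-y|,\qquad s_1=\int_{-T_0}^{T_0}s_0\circ\Phi^t\,dt.$$
Locally uniformly in $\kappa\in K$ and $t$,
$$s_0(\Phi^t(\kappa+X))=|Q_+\,dy\,d\Phi^tX|-|Q_-\,dy\,d\Phi^tX|+o(|X|),$$
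where $Q_\pm$ and $dy$ are evaluated at $\Phi^t\kappa$. The main term is independent of $X_0$. For $\kappa$ near $K_{J_2}$ and $|t|\le T_0$, it equals
$$|d\Phi^tX_+|-|d\Phi^tX_-|+O(\epsilon_0)(|X_+|+|X_-|).$$
For small $\epsilon_0$, this proves the assertions about blow-ups for $s_1$. Since $H_{p_0}s_1=s_0\circ\Phi^{T_0}-s_0\circ\Phi^{-T_0}$, it also gives
$$H_{p_0}s_1(\kappa+X)\ge|X_+|+|X_-|-o(|X|).$$
Take $\kappa=\varpi(\rho)$ and $X=y(\rho)$. Then $X=y(\kappa+X)=dy(X_++X_-)+o(|X|)$, so that $\delta(\rho)\le|X|\le C(|X_+|+|X_-|)$. Hence $H_{p_0}s_1\ge c\delta$ near $K_{J_2}$. Let $\chi_1\ge0$ be a cut-off supported in that neighborhood and in $\{|x|<R_1\}$, equal to $1$ near $K_{J_2}$.

We extend $\chi_1s_1$ by a classical device (see [GS1]). The set
$$Z=\{p\in J_2,\ |x|\le R_1\}\setminus\operatorname{int}\{\chi_1=1\}$$
is compact, and each of its points escapes in at least one time direction. By (2.5), a whole neighborhood of the point then escapes at linear speed in that direction. So we can choose finitely many $0\le f_j\in C_0^\infty$, each supported in such a neighborhood, with $\sum f_j>0$ on $Z$. Put
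$$G_j=\int_0^\infty f_j\circ\Phi^{-t}dt\quad\text{or}\quad G_j=-\int_0^\infty f_j\circ\Phi^tdt,$$
according as the escape is forward or backward. Only times $t\le C\langle x\rangle$ contribute. Thus $G_j$ is smooth, vanishes near $K$, and satisfies $H_{p_0}G_j=f_j$ and $|G_j|+|\nabla G_j|\le Ce^{C|x|}$.

Take $\psi_2\in C_0^\infty(J_2;[0,1])$ equal to $1$ on $J_1$. For $C'$ large, the function $G=\psi_2(p)(\chi_1s_1+C'\sum G_j)$ satisfies $H_{p_0}G\ge0$ everywhere, and $H_{p_0}G\ge c\delta$ on $\{|x|\le R_1,\ p\in J_1\}$. Finally let $s=\beta(x)G$, where $\beta>0$ is smooth, equals $1$ for $|x|\le R_1$, and equals $e^{-C''|x|}$ near infinity. For $C''$ large, $s$ is bounded and Lipschitz. Since $\nabla\log\beta$ is bounded, (3.1) follows. ∎

For $L\ge1$ and $0<\varepsilon\le1/L$, set
$$\ell=-L\operatorname{arcsinh}(\varepsilon s/\sqrt h),\qquad\text{so that}\qquad H_{p_0}\ell=-L\,\frac{H_{p_0}s}{\sqrt{s^2+h/\varepsilon^2}}.$$
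In the rest of this section, $c_0$ and $C_0$ denote constants independent of $L$, $\varepsilon$ and $M$. We have $|s|\le C_0\delta$. So (3.1) and the bound $q\ge c\chi_0$ give, for $M\ge C_0L$,
$$H_{p_0}\ell\le C_0L\ \text{ everywhere},\qquad H_{p_0}\ell-Mq\le-c_0L\ \text{ on }\{p\in J_1,\ \delta\ge\sqrt h/\varepsilon\}.\tag{3.3}$$

Define $\log w$ as the convolution of $\ell$ with a fixed mollifier rescaled to size $\sqrt h$. Then
$$|\log w-\ell|\le C_0,\qquad|\partial^\alpha\log w|\le C_\alpha L\varepsilon h^{-|\alpha|/2}\quad(|\alpha|\ge1).\tag{3.4}$$
The inequality $|\operatorname{arcsinh}a-\operatorname{arcsinh}b|\le2\log(1+|a-b|)$ shows that $w$ is a weight with exponent $2L$, uniformly in $\varepsilon$. Also $w^{\pm1}\le C\min(\langle\delta/\sqrt h\rangle^L,h^{-L/2})$.

By (3.4) and property (a) of Appendix A, both $w\#w^{-1}$ and $w^{-1}\#w$ equal $1+O(\varepsilon)$ in $S_{1/2}(1)$. Given $L$, we fix $\varepsilon$ small. Then $W=\operatorname{Op}(w)$ is invertible, and $W^{-1}=\operatorname{Op}(\tilde w)$ with $\tilde w\in S_{1/2}(w^{-1})$.

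Lemma 3.2 gives $w\in\mathcal A$. Any limit of the blow-ups $\tilde w^{\kappa_h}$ is a two-sided inverse of $w_\kappa$. It is therefore unique and independent of $X_0$, and so $\tilde w\in\mathcal A$.

For $\kappa\in K_{J_1}$, let $\mathcal H_\kappa$ be the space of distributions on $E_+(\kappa)$ with norm $\|\hat w_\kappa u\|_{L^2}$. Norms of operators on these fibers will refer to the spaces $\mathcal H_\kappa$. Let $\Theta u$ be the Taylor polynomial of $u$ at $0$ of degree less than $k$.

**Lemma 3.3.** *Let $k$ be large enough, depending on $\Gamma$, and let $L\ge2k+m$. Then $\Theta$ is a bounded projector on $\mathcal H_\kappa$, and uniformly for $\kappa\in K_{J_1}$,*
$$\|\mathcal L^t_\kappa(1-\Theta)\|\le Ce^{-(\Gamma+1)t},\qquad t\ge0.\tag{3.5}$$
*Let $\Pi_\kappa=Q_\kappa\Theta$, where $Q_\kappa$ is a continuous family of linear maps on the polynomials of degree less than $k$. Put $\Pi^\nu_\kappa=e^{-\nu|x|^2}\Pi_\kappa e^{\nu\Delta}$. Then, as $\nu\to0$,*
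$$\|\mathcal L^t_\kappa(\Pi^\nu_\kappa-\Pi_\kappa)\|=O_T(\sqrt\nu)\qquad\text{for }|t|\le T.\tag{3.6}$$

*Proof.* Write $X=(x,\xi)$ and $Y=(y,\eta)$ for points of $T^*E_+$ over $\kappa$ and $\Phi^t\kappa$. By property (d) of Appendix A, the norm of an operator $B$ is controlled by the $L^2$ operator norm of the kernel
$$\Omega(X,Y)\langle B\varphi_X,\varphi_Y\rangle,\qquad\Omega(X,Y)=w_{\Phi^t\kappa}(Y)/w_\kappa(X).$$
From (3.2) and the weight property,
$$\Omega(X,Y)\le C(\langle y\rangle\langle\xi\rangle)^{-L}(\langle x\rangle\langle\eta\rangle)^{2L}.\tag{3.7}$$
For $|\alpha|<k$, the Gaussians satisfy
$$|\partial^\alpha\varphi_X(0)|\le C\langle\xi\rangle^ke^{-|x|^2/4},\qquad|\langle x^\alpha,\varphi_Y\rangle|\le C\langle y\rangle^ke^{-|\eta|^2/4}.\tag{3.8}$$
Hence $\mathcal H_\kappa$ contains the polynomials of degree less than $k$, and the functionals $u\mapsto\partial^\alpha u(0)$ are continuous on it. This proves the first assertion.

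For bounded $t\ge0$, (3.3) gives $w\circ\Phi^t\le Cw$, and so $\mathcal L^t_\kappa$ is bounded. It remains to prove (3.5) when $D=D^t_\kappa$ has small $\varrho=\|D^{-1}\|$. In singular value coordinates, a Gaussian integral gives
$$|\langle\mathcal L^t\varphi_X,\varphi_Y\rangle|\le\exp\big(-\tfrac14|x-D^{-1}y|^2-\tfrac14|\eta-{}^tD^{-1}\xi|^2\big).\tag{3.9}$$
By (3.8),
$$|\langle\mathcal L^t\Theta\varphi_X,\varphi_Y\rangle|\le C(\langle y\rangle\langle\xi\rangle)^ke^{-c(|x|^2+|\eta|^2)}.\tag{3.10}$$

Consider first the region $\max(|y|,|\xi|)\le1/\varrho$. There (3.9) is also bounded by the right side of (3.10). On the other hand, Taylor's formula gives $|\mathcal L^t(1-\Theta)\varphi_X(x')|\le C(\varrho|x'|\langle\xi\rangle)^k$, and therefore
$$|\langle\mathcal L^t(1-\Theta)\varphi_X,\varphi_Y\rangle|\le C(\varrho\langle y\rangle\langle\xi\rangle)^k.$$
Take the geometric mean of the two bounds and use (3.7). This part of the kernel has Hilbert–Schmidt norm $O(\varrho^{k/2})$.

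In the complementary region, we treat $\mathcal L^t\Theta$ and $\mathcal L^t$ separately. By (3.7) and (3.10), the first has Hilbert–Schmidt norm $O(\varrho^k)$. For the second, put $X'=(D^{-1}y,\xi)$ and $Y'=(y,{}^tD^{-1}\xi)$. If $|y|\ge|\xi|$, then (3.2) gives
$$w_{\Phi^t\kappa}(Y')\le C|y|^{-L},\qquad w_\kappa(X')^{-1}\le C(\varrho|y|)^L.$$
The case $|\xi|\ge|y|$ is symmetric. In both cases $\Omega(X',Y')\le C\varrho^L$, and so
$$\Omega(X,Y)\le C\varrho^L\langle X-X'\rangle^{2L}\langle Y-Y'\rangle^{2L}.$$
With (3.9), Schur's test bounds this part by $C\varrho^L|\det D|$.

Altogether, $\|\mathcal L^t(1-\Theta)\|\le C(\varrho^{k/2}+\varrho^L|\det D|)$. Since $\varrho\le C_0e^{-c_0t}$ and $|\det D|\le e^{C_0t}$, we obtain (3.5) for large $k$.

For (3.6), all derivatives of $\mathcal L^t((1-e^{-\nu|x|^2})x^\alpha)$ are $O_T(\sqrt\nu\langle x\rangle^k)$ when $|\alpha|<k$. Integrating by parts, its scalar product with $\varphi_Y$ is $O_T(\sqrt\nu\langle y\rangle^k\langle\eta\rangle^{-\infty})$. The same argument after Fourier transformation gives
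$$\partial^\alpha(1-e^{\nu\Delta})\varphi_X(0)=O(\sqrt\nu\langle\xi\rangle^k\langle x\rangle^{-\infty}).$$
We conclude with (3.7) and (3.8). ∎

We now return to $U(t)$. Let $a\in a_\infty+\mathcal J$ with $a_\infty\in\{0,1\}$. Let $t\in\mathbb R$, with $t\ge0$ if $a_\infty=1$. Put
$$U(t,a)=WU(t)\operatorname{Op}(a)W^{-1},\qquad b_t(a)=\big((w\psi(p)e_t)\circ\Phi^t\big)\,\#\,a\,\#\,\tilde w.$$
By (3.3), $b_t(a)\in\mathcal A\cap S_{1/2}(1)$, and $b_t(a)\in\mathcal J$ if $a\in\mathcal J$. Lemma A.1 shows in the same way that $We^{-itP_0/h}\operatorname{Op}(a)W^{-1}$ is bounded. Together with (2.6), it gives
$$U(t,a)=e^{-itP_0/h}\operatorname{Op}(b_t(a))+O(\sqrt h),\qquad(hD_t+WP_\theta W^{-1})U(t,a)=O(h^2),\tag{3.11}$$
locally uniformly in $t$. Since $e_t=1$ on $K$,
$$\widehat{b_t(a)}_\kappa=\psi(p(\kappa))\,(\mathcal L^t_\kappa)^{-1}\,\hat w_{\Phi^t\kappa}\,\mathcal L^t_\kappa\,\hat a_\kappa\,\hat w_\kappa^{-1}.\tag{3.12}$$
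The operator $\mathcal L^t_\kappa$ is unitary between the $L^2$ spaces. So (3.12) has the same singular values as $\psi(p)\mathcal L^t_\kappa\hat a_\kappa:\mathcal H_\kappa\to\mathcal H_{\Phi^t\kappa}$.

**Proposition 3.4.** *Let $L$ be large enough. There is $C$, independent of $a$ and $t$, such that for admissible times $t_h\to t$,*
$$\limsup_{h\to0}\|U(t_h,a)\|\le\sup_{\kappa\in K_{J_1}}\|\psi(p)\mathcal L^t_\kappa\hat a_\kappa\|+Ca_\infty e^{-(\Gamma+1)t}.$$

*Proof.* By (3.11) and Lemma A.2, it suffices to bound $\|\operatorname{Op}_1(b_\infty)\|$, where $b_\infty$ is the limit of the blow-ups of $b_{t_h}(a)$ at some points $\rho_h$. We pass to subsequences freely.

Suppose that $\delta_1(\rho_h)=O(\sqrt h)$. Then $b_\infty$ is a translate of the normal symbol of $b_t(a)$ at some $\kappa\in K_{J_1}$. By linear symplectic invariance, $\operatorname{Op}_1(b_\infty)$ is unitarily equivalent to the tensor product of the identity with (3.12). This gives the first term.

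Suppose that $\delta_1(\rho_h)/\sqrt h\to\infty$. Then $a^{\rho_h}\to a_\infty$. We may assume that $a_\infty=1$ and $p(\rho_h)\in\operatorname{supp}\psi$, since otherwise $b_\infty=0$. It follows that $\delta(\Phi^\tau\rho_h)/\sqrt h\to\infty$, uniformly for bounded $\tau$.

Let $j_0=\lfloor t\rfloor+1$ and $\tau_j=jt_h/j_0$. For $0\le j\le j_0$, define
$$S_j=\lim d\Phi^{\tau_j}(\rho_h),\qquad v_j=\lim\frac{(we_{\tau_j})^{\Phi^{\tau_j}\rho_h}}{w(\rho_h)}.$$
Then $\operatorname{Op}_1(b_\infty)$ is $\operatorname{Op}_1(v_{j_0}\circ S_{j_0})\operatorname{Op}_1(v_0)^{-1}$ times a constant in $[0,1]$. The inequalities (3.3) and (3.4) pass to the limit:
$$v_{j+1}\circ S_{j+1}\le C_0e^{-c_0Lt/j_0}\,v_j\circ S_j,\qquad v_j(X)\le e^{C_0|X-Y|}v_j(Y).$$
In particular, either $b_\infty=0$ or all the $v_j$ are positive.

The matrix $S=S_{j+1}S_j^{-1}$ has norm at most $C_0$. So its metaplectic operator $\mathcal M_j$ satisfies $|\langle\mathcal M_j\varphi_X,\varphi_Y\rangle|\le e^{-c_0|Y-SX|^2}$. In the norms of Appendix A (d), Schur's test gives
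$$\|\mathcal M_ju\|_{v_{j+1}}\le C_0e^{-c_0Lt/j_0}\|u\|_{v_j}.$$
We multiply these estimates, and use (d) only at $j=0$ and $j=j_0$. This yields $\|\operatorname{Op}_1(b_\infty)\|\le C\,C_0^{t+1}e^{-c_0Lt}$, with $C$ independent of $t$. It suffices to take $c_0L\ge\Gamma+1+\log C_0$. ∎

We fix $k$, then $L$, then $\varepsilon$ and $M$.

*Proof of Theorem 2.6.* Let $\Pi_\kappa$ be $\Theta$ followed by the projection onto the slow bundle along the fast one. We may assume that $k$ was chosen so large that there is no slow part in degrees $\ge k$. By (2.3) and (3.5), for some $0<c\le1$ and all $t\ge0$,
$$\|\mathcal L^t(1-\Pi)\|\le Ce^{-(\gamma+c)t},\qquad\|\mathcal L^{-t}\Pi\|\le Ce^{(\gamma-c)t}.$$
Given $T$, choose $\nu$ so small that (3.6) is at most $e^{-(\Gamma+1)T}$. The operators $\Pi^\nu_\kappa$ have Schwartz kernels, which depend continuously on $\kappa$. After multiplication by an energy cut-off, Lemma 3.1 (ii) provides $a\in\mathcal J$ with
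$$\hat a_\kappa=\Pi^\nu_\kappa\qquad\text{when }p(\kappa)\in\operatorname{supp}\psi.\tag{3.13}$$
Apply Proposition 3.4 to $1-a$ and to $a$. The estimates are uniform on $[0,T]$ because the proposition allows $t$ to depend on $h$. ∎

## 4. Proof of the asymptotics of resonances

Fix $\Gamma$ and a compact interval $J_0\subset I$ containing $J$ in its interior. Take $\psi=1$ near $J_0$, and put $A=WP_\theta W^{-1}$.

Let $\gamma\le\Gamma$ be a gap value. For large $T$, let $a$ be as in (3.13), with $a=0$ if $\gamma=0$, and set $\epsilon_T=e^{-cT/2}$. The constants in terms $O(\epsilon_T)$ are independent of $T$, provided $h\le h(T)$. Choose $\vartheta\in C_0^\infty((-T,T);[0,1])$ equal to $1$ on $[1-T,T-1]$, with $|\vartheta'|\le2$. Define
$$G_\gamma(t)=\vartheta(t)U(t,1-a)\ \text{ for }t>0,\qquad G_\gamma(t)=-\vartheta(t)U(t,a)\ \text{ for }t<0.$$

For $z$ in a fixed complex neighborhood of $J_0$, the symbol $p-z$ is elliptic on $\operatorname{supp}(1-\psi(p))$. Two steps of the elliptic parametrix construction, followed by conjugation by $W$, give a holomorphic family $R_1(z)=O(1)$ with
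$$(A-z)R_1(z)=1-U(0,1)+O(h^2).$$

**Lemma 4.1.** *For $\operatorname{Re}z\in J_0$ and $|\gamma(z)-\gamma|\le c/2$, the operator $A-z$ is invertible, with inverse $O(h^{-1})$. When $\gamma(z)=\gamma$,*
$$(A-z)^{-1}=\frac ih\int e^{itz/h}\widetilde G_\gamma(t)\,dt+R_1(z)+O(\epsilon_T),\tag{4.1}$$
*where $\widetilde G_\gamma$ is independent of $z$ and $\sup_te^{\gamma t}\|\widetilde G_\gamma(t)-G_\gamma(t)\|=O(\epsilon_T)$.*

*Proof.* Let $R_0(z)=\frac ih\int e^{itz/h}G_\gamma(t)\,dt$. By Theorem 2.6, $\|e^{itz/h}G_\gamma(t)\|\le Ce^{-c|t|/2}$, so $R_0=O(h^{-1})$. The jump of $G_\gamma$ at $0$ is $U(0,1)$. Integrating by parts and using (3.11), we get
$$(A-z)(R_0+R_1)=1+\int e^{itz/h}\mathcal E(t)\,dt+O(h^2).$$
Here $\mathcal E$ is supported in $[-T,T]$ and is independent of $z$. It consists of the terms containing $\vartheta'$ and of an error $O_T(h)$. Thus $\int\|e^{itz/h}\mathcal E(t)\|\,dt=O(\epsilon_T)$.

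For large $T$, the right side is invertible by a Neumann series. Since $A-z$ has index $0$, it is invertible. We obtain (4.1) with $\widetilde G_\gamma=\sum_{j\ge0}G_\gamma*(-\mathcal E)^{*j}$. The last estimate follows from the convolution inequality $L^\infty*L^1\subset L^\infty$, with weight $e^{\gamma t}$. ∎

**Theorem 2.1** follows by covering $G$ with finitely many such intervals, since $\|W^{\pm1}\|=O(h^{-L/2})$ and the distortion can be placed outside the support of any given cut-off.

To count resonances, take $\chi\in C_0^\infty(\mathring J_0;[0,1])$ and $t\in\mathbb R$. Define
$$f_{\gamma,t}(\zeta)=\frac1{2\pi i}\int_{\mathbb R-i\gamma h}\frac{\chi(\operatorname{Re}z)e^{-itz/h}}{\zeta-z}\,dz.$$
By Lemma 4.1, this function is holomorphic near the spectrum of $A$, and it vanishes at infinity. The operator $f_{\gamma,t}(A)$ is given by the same integral, with $(A-z)^{-1}$ in place of $(\zeta-z)^{-1}$.

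The $\bar\partial$-derivative of the numerator is $\frac12\chi'(\operatorname{Re}z)e^{-itz/h}$. For fixed $t$, the Cauchy–Pompeiu formula therefore gives, uniformly in $\zeta$,
$$(f_{0,t}-f_{\gamma,t})(\zeta)=\chi(\operatorname{Re}\zeta)e^{-it\zeta/h}\,\mathbf 1_{0<\gamma(\zeta)<\gamma}+O(h|\log h|).\tag{4.2}$$
If $t>0$, the same formula in the lower half-plane gives
$$f_{0,t}(\zeta)=\chi(\operatorname{Re}\zeta)e^{-it\zeta/h}+O(h|\log h|)\qquad\text{for }\operatorname{Im}\zeta<0.\tag{4.3}$$

**Lemma 4.2.** *For fixed $t$ and large $T$,*
$$(f_{0,t}-f_{\gamma,t})(A)=e^{-itP_0/h}\operatorname{Op}(\chi(p)b_t(a))+O_t(\epsilon_T).\tag{4.4}$$
*For fixed $t>0$,*
$$f_{0,t}(A)=e^{-itP_0/h}\operatorname{Op}(\chi(p)b_t(1))+o(1).\tag{4.5}$$

*Proof.* Let $k_h(\tau)=(2\pi h)^{-1}\int\chi(E)e^{i\tau E/h}dE$. Then $\int|k_h|=O(1)$ and $\int|\tau k_h|=O(h)$. The first term of (4.1) contributes to $f_{\gamma,t}(A)$ the operator
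$$\int k_h(\tau-t)e^{\gamma(\tau-t)}\widetilde G_\gamma(\tau)\,d\tau=\int k_h(\tau-t)G_\gamma(\tau)\,d\tau+O_t(\epsilon_T).$$
The contributions of $R_1$ on the two lines differ by $O(h)$, by Stokes' formula. Moreover, $G_0(\tau)-G_\gamma(\tau)=\vartheta(\tau)U(\tau,a)$ for all $\tau\ne0$.

Now use (3.11). Since $\partial_\tau b_\tau(a)\in h^{-1/2}S_{1/2}(1)$, replacing $\vartheta(\tau)b_\tau(a)$ by $b_t(a)$ costs $O_T(\sqrt h)$. Finally,
$$\int k_h(\tau-t)e^{-i\tau P_0/h}d\tau=e^{-itP_0/h}\chi(P_0),\qquad\chi(P_0)=\operatorname{Op}(\chi(p))+O(h).$$
This proves (4.4).

The proof of (4.5) is the same, with $G_0$ alone. In that case the contribution of $R_1$ is $O(h)$ by an integration by parts in $z$, and $T$ can be taken arbitrarily large. ∎

*Proof of the inequality (2.4).* Here $\gamma\le\Gamma$ is arbitrary. Take $\chi=1$ on $J$. Define $a\in\mathcal J$ as in (3.13), but with $\Pi=\Theta$. Fix $t$ large, and then $\nu$ small. Since $b_t(1)=b_t(a)+b_t(1-a)$, Lemma 3.3, Proposition 3.4 and (4.5) give, for small $h$,
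$$e^{\gamma t}\big\|f_{0,t}(A)-e^{-itP_0/h}\operatorname{Op}(\chi(p)b_t(a))\big\|\le Ce^{-t}\le\tfrac12.$$

Apply Lemma A.3 (i) on the sum of the generalized eigenspaces of $A$ for the $z\in\operatorname{Res}_J(P)$ with $\gamma(z)\le\gamma$. Then use Lemma 3.1 (iii) and (3.12), and let $\nu\to0$. We obtain
$$\limsup_{h\to0}(2\pi h)^d\sum_z\log^+|e^{\gamma t}f_{0,t}(z)|\le\int_{K_{J_0}}\sum_j\log^+\big(\tfrac12+e^{\gamma t}s_j(\mathcal L^t_\kappa\Theta)\big)\,d\kappa.\tag{4.6}$$

By (4.3), each term on the left equals $t(\gamma-\gamma(z))+o(1)$, uniformly in $z$. So only $O(h^{-d})$ of these resonances have $\gamma(z)\le\gamma-1$. Since $J$, $\gamma$ and $\Gamma$ are arbitrary,
$$\#\{z\in\operatorname{Res}_{J'}(P);\ \gamma(z)\le C\}=O(h^{-d})\tag{4.7}$$
for every $C$ and every compact $J'\subset I$. The errors $o(1)$ in (4.6) can therefore be dropped.

The norm of $\mathcal H_\kappa$ is uniformly equivalent to the norm of Section 2.1 on polynomials of degree less than $k$. By (2.2), the integrand in (4.6) is thus at most
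$$C+\sum_{|\alpha|<k}\Big(\gamma t-\sum_j(\alpha_j+\tfrac12)\log\sigma_j(D^t_\kappa)\Big)_+.$$
Divide by $t$ and let $t\to\infty$, using dominated convergence. Letting $J_0$ decrease to $J$ gives (2.4). ∎

*Proof of Theorem 2.2.* Let $\gamma$ be a gap value, and let $a$ be given by (3.13) for the slow projector. Put
$$f=f_{0,0}-f_{\gamma,0},\qquad F=\operatorname{Op}(\chi(p)b_0(a)).$$
The normal operator of $F$ is $\chi(p)\hat w_\kappa\Pi^\nu_\kappa\hat w_\kappa^{-1}$. Its rank and norm are bounded independently of $T$, and $\|\Pi^\nu_\kappa-\Pi_\kappa\|\le\epsilon_T$. Proposition 3.4 gives $\|F\|\le C$ for $h\le h(T)$. By (4.4),
$$\|f(A)^2-F^2\|\le r/2,\qquad r=C'\epsilon_T,$$
with $C'$ independent of $T$.

Since $\Pi_\kappa$ is a projector of rank $r_\gamma$, Lemma 3.1 (iii) gives
$$\lim_{h\to0}(2\pi h)^d\operatorname{tr}F^2=\int_K\chi(p)^2r_\gamma\,d\kappa+O(r).\tag{4.8}$$
The same lemma and Horn's inequality $\prod_{j\le i}s_j(F^2)\le\prod_{j\le i}s_j(F)^2$ give, for $h\le h(T)$,
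$$\sum_j\log\Big(1+\frac{2s_j(F^2)}r\Big)\le\sum_j\log\Big(1+\frac{2s_j(F)^2}r\Big)\le Ch^{-d}\log\frac1r.\tag{4.9}$$

The spectrum of $f(A)^2$ is the image of $\operatorname{spec}(A)\cup\{\infty\}$ under $f^2$, and the spectral projections correspond [DS, VII.9]. By (4.2), for small $h$, a point $z\in\operatorname{spec}(A)$ with $|f(z)|^2>r$ satisfies $\operatorname{Re}z\in\operatorname{supp}\chi$ and $0<\gamma(z)<\gamma$. It is therefore a resonance. Using (4.2) and (4.7), we find that the eigenvalues $\mu$ of $f(A)^2$ satisfy
$$\sum_{|\mu|>r}\mu\Big(1-\frac{r^2}{|\mu|^2}\Big)=\sum_{\gamma(z)<\gamma}\chi(\operatorname{Re}z)^2+O\big((r+o(1))h^{-d}\big),$$
where the sum on the right runs over the resonances. Lemma A.3 (ii), (4.8) and (4.9) now yield
$$\limsup_{h\to0}\Big|(2\pi h)^d\sum_{\gamma(z)<\gamma}\chi(\operatorname{Re}z)^2-\int_K\chi(p)^2r_\gamma\,d\kappa\Big|\le Cr\log\frac1r.$$
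The left side does not depend on $T$, so it vanishes. We conclude by approximating $\mathbf 1_J$ from above and from below by functions $\chi^2$. ∎

*End of the proof of Theorem 2.3.* Let $\gamma$ be a gap value, and take $\chi=1$ on $J$. We repeat the proof of (4.6) at a negative time $-t$, using (4.2) and (4.4) with $T\to\infty$. For $z\in\operatorname{Res}_J(P)$ with $\gamma(z)<\gamma$, we have $|(f_{0,-t}-f_{\gamma,-t})(z)|=e^{t\gamma(z)}+o(1)$. Hence
$$t\,\limsup_{h\to0}(2\pi h)^d\sum_{\gamma(z)<\gamma}\gamma(z)\le\int_{K_{J_0}}\sum_j\log^+\big(\tfrac12+s_j(\mathcal L^{-t}_\kappa\Pi_\kappa)\big)\,d\kappa.$$

The singular values of $\mathcal L^{-t}$ on the slow bundle are bounded from below. So the integrand is at most $C+\log|\det\mathcal L^{-t}_\kappa|_{\rm slow}|$. By invariance of the volume, the integral is at most $C-\int_{K_{J_0}}\log|\det\mathcal L^t_\kappa|_{\rm slow}|\,d\kappa$. Divide by $t$, let $t\to\infty$, and let $J_0$ decrease to $J$. This gives
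$$\limsup_{h\to0}(2\pi h)^d\sum_{\gamma(z)<\gamma}\gamma(z)\le\int_{K_J}\sum_{\gamma_\alpha<\gamma}\gamma_\alpha\,d\kappa.$$
Subtracting this from $\gamma$ times the Weyl law gives the lower bound that matches (2.4). ∎

*Proof of Corollary 2.4.* Theorems 2.2 and 2.3, applied at $\gamma'$ and $\gamma''$, give the equality for affine $\phi$. For $\gamma\in[\gamma',\gamma'']$, they also give the exact limit of the part of (2.4) with $\gamma(z)<\gamma'$. Subtracting this part proves the inequality for $\phi=(\gamma-\cdot)_+$ on $[\gamma',\gamma'']$. Every continuous convex function is a uniform limit of affine functions plus positive combinations of these, and (4.7) controls the error.

For the last assertion, divide $J$ into short intervals. On each of them take $\phi=|\cdot-\bar\gamma(E)|$, with $E$ a point of the interval. Sum the inequalities and let the mesh tend to $0$. ∎

*Proof of Proposition 2.5.* By compactness, $K_{\bar I}$ shrinks to $(0,0)$ as $I$ shrinks to $E_0$. The center manifold theorem [HPS] provides a locally invariant $C^2$ manifold $W^c$, tangent to $\{x_j=\xi_j=0,\ j\le m\}$, which contains every trajectory that stays near $(0,0)$. It is symplectic near $(0,0)$, and $p|_{W^c}$ has a non-degenerate minimum there. For small $I$, the local set $W^c\cap p^{-1}(I)$ is therefore invariant and equal to $K$. This is (H2).

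In a continuous trivialization, $d\Phi^1|_N$ is uniformly close to the constant hyperbolic matrix with eigenvalues $e^{\pm\lambda_j}$. Exponential dichotomies persist under small uniform perturbations, with continuous splittings close to the original ones. This gives (H3). The same argument applies to $e^\gamma\mathcal L^1$ on each of the finitely many $\mathcal P^k$ that are not already fast by (H3). It gives (2.3) and the value of $r_\gamma$. ∎

## Appendix A. Microlocal and spectral tools

We write $\operatorname{Op}$ for the semiclassical Weyl quantization, $\operatorname{Op}_1$ for the case $h=1$, and $\#$ for the corresponding products. The class $S(\mathfrak m)$ is defined by $|\partial^\alpha a|\le C_\alpha\mathfrak m$.

A *weight* with exponent $j$ is a positive function with $\mathfrak m(\rho)\le C\langle(\rho-\rho')/\sqrt h\rangle^j\mathfrak m(\rho')$. The class $S_{1/2}(\mathfrak m)$ is defined by $|\partial^\alpha a|\le C_\alpha h^{-|\alpha|/2}\mathfrak m$. The blow-up $a\mapsto a^\rho$ turns this calculus into the calculus with $h=1$, and $\operatorname{Op}(a)$ is unitarily equivalent to $\operatorname{Op}_1(a^\rho)$.

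We use the following standard facts (see [Zw, Chapters 4 and 8] and [Hö, Section 18.5]).

**(a)** We have $S_{1/2}(\mathfrak m)\#S_{1/2}(\mathfrak m')\subset S_{1/2}(\mathfrak m\mathfrak m')$. The remainder after $j$ terms in the expansion of $a\#b$ is controlled by products of seminorms of $h^{j/2}\nabla^ja$ and $h^{j/2}\nabla^jb$.

**(b)** For $h=1$, the product $\#$ is continuous for $C^\infty_{\rm loc}$ convergence on bounded subsets of each $S(\langle X\rangle^j)$.

**(c)** There is $n_0$ such that
$$\|\operatorname{Op}_1(a)\|\le C\max_{|\alpha|\le n_0}\|\partial^\alpha a\|_\infty,\qquad\|a\|_\infty\le C\max_{|\alpha|\le n_0}\|\operatorname{Op}_1(\partial^\alpha a)\|.$$
If $a\in S_{1/2}(1)$ and $\operatorname{Op}(a)$ has a uniformly bounded inverse, then this inverse has its symbol in $S_{1/2}(1)$.

**(d)** Let $\varphi_X$ be the standard Gaussian centered at $X$, for $h=1$. For a weight $v$, put $\|u\|_v=\|v(X)\langle u,\varphi_X\rangle\|_{L^2(dX)}$. If $a\in S(v)$, then $\langle\operatorname{Op}_1(a)\varphi_X,\varphi_Y\rangle=O(v(X)\langle X-Y\rangle^{-\infty})$. By Schur's test, $\|\operatorname{Op}_1(a)u\|\le C\|u\|_v$. The two norms are equivalent if $a$ has a $\#$-inverse in $S(1/v)$.

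**Lemma A.1.** *Let $a\in S_{1/2}(\mathfrak m)$, with $\mathfrak m\le h^{-C}$. For every $j$, locally uniformly in $t$,*
$$e^{itP_0/h}\operatorname{Op}(a)e^{-itP_0/h}=\operatorname{Op}(a\circ\Phi^t+\sqrt h\,r)+O_{L^2\to L^2}(h^j),\qquad r\in S_{1/2}(\mathfrak m\circ\Phi^t).$$

*Proof.* The even terms cancel in a commutator, and $p_0\in S(1)$. So (a) gives
$$\tfrac ih[P_0,\operatorname{Op}(a)]-\operatorname{Op}(H_{p_0}a)\in\sqrt h\operatorname{Op}(S_{1/2}(\mathfrak m)).$$
By Duhamel's formula, the left side of the statement equals
$$\operatorname{Op}(a\circ\Phi^t)+\sqrt h\int_0^te^{i\tau P_0/h}\operatorname{Op}(r_\tau)e^{-i\tau P_0/h}d\tau,\qquad r_\tau\in S_{1/2}(\mathfrak m\circ\Phi^{t-\tau}).$$
We iterate this identity. After $i$ steps the remainder has norm $O(h^{i/2-C})$. ∎

**Lemma A.2.** *Let $b\in S_{1/2}(1)$ and $\Lambda>0$. Suppose that $\|\operatorname{Op}_1(b_\infty)\|\le\Lambda$ for every local limit $b_\infty$ of blow-ups $b^{\rho_h}$ along a sequence $h\to0$. Then $\limsup\|\operatorname{Op}(b)\|\le\Lambda$.*

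*Proof.* Let $c=\bar b\#b$. By (c), for each $j$,
$$\|\operatorname{Op}(b)\|^{2j}\le C\sup_\rho\max_{|\alpha|\le n_0}|\partial^\alpha(c^\rho)^{\#j}(0)|.$$
Choose a sequence realizing the upper limit of the right side, and extract a limit $c_\infty=\bar b_\infty\#b_\infty$. By (b) and (c), this upper limit is at most
$$C\max_{|\alpha|\le2n_0}\|\operatorname{Op}_1(\partial^\alpha c_\infty^{\#j})\|.$$
In Leibniz's formula, at most $2n_0$ of the $j$ factors are differentiated. The last quantity is therefore at most $Cj^{2n_0}\Lambda^{2j}$, with $C$ independent of $j$. Take $2j$-th roots and let $j\to\infty$. ∎

**Lemma A.3.** *Let $B=F+R$ be a bounded operator on a Hilbert space, with $F$ of trace class.*

*(i) If $\|R\|\le\frac12$, the eigenvalues $\mu$ of $B$ on any finite-dimensional invariant subspace satisfy*
$$\sum\log^+|\mu|\le\sum_j\log^+\big(\tfrac12+s_j(F)\big).$$

*(ii) If $\|R\|\le r/2$, the eigenvalues of $B$, counted with algebraic multiplicity, satisfy*
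$$\Big|\operatorname{tr}F-\sum_{|\mu|>r}\mu\Big(1-\frac{r^2}{|\mu|^2}\Big)\Big|\le4r\sum_j\log\Big(1+\frac{2s_j(F)}r\Big).$$

*Proof.* The singular values of a restriction of $B$ are at most $s_j(F)+\|R\|$. So (i) is Weyl's inequality [GK, Chapter II].

For (ii), let $H$ be the sum on the right side, and put
$$\mathcal D(\zeta)=\det\big(1-\zeta F(1-\zeta R)^{-1}\big).$$
This function is holomorphic near $\{|\zeta|\le1/r\}$, where $\log|\mathcal D|\le H$. Its zeros are the numbers $1/\mu$, with the same multiplicities [GK, Chapter IV]. Moreover, $\mathcal D(0)=1$ and $\mathcal D'(0)=-\operatorname{tr}F$. Differentiating the Poisson–Jensen formula at $0$ gives
$$-\operatorname{tr}F=-\sum_{|\mu|>r}\mu\Big(1-\frac{r^2}{|\mu|^2}\Big)+\frac r\pi\int_0^{2\pi}e^{-i\omega}\log|\mathcal D(e^{i\omega}/r)|\,d\omega.$$
The mean of $\log|\mathcal D|$ on the circle is nonnegative. The mean of its absolute value is therefore at most $2H$, and (ii) follows. ∎
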